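\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{que*}{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\BF}{\texttt{BF}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\tow}{\operatorname{tow}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}

\title{Dynamic Edge Orientation on Low-Arboricity Graphs:\\
The Amortized Cost is $2^{\Theta(\log^* n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{dynamic edge orientation problem} of Brodal and Fagerberg, an $n$-node graph of arboricity at most $\alpha$ changes by edge insertions and deletions, and the task is to keep all out-degrees $O(\alpha)$ while flipping few edges. Hiken and Wein recently lowered the amortized number of flips from $O(\log n)$ to $O(\alpha\log\log n)$. Later work reached the $k$-fold iterated logarithm for every fixed $k$, at an out-degree that grows with $k$. It remained open whether a constant number of flips suffices.

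We show that the correct bound is $2^{\Theta(\log^* n)}$. The Brodal--Fagerberg algorithm maintains out-degree $O(\alpha)$ with $2^{O(\log^* n)}$ amortized flips. Conversely, any constant out-degree requires $\Omega(2^{\log^* n})$ amortized flips, even on forests and even when all updates are known in advance. The two bounds extend to every out-degree $\Delta$ above a fixed multiple of $\alpha$, with $\log^* n-\log^*(\Delta/\alpha)$ in the exponent.
\end{abstract}

\section{Introduction}

The \emph{arboricity} of a graph is the least number of forests that cover its edges. A \emph{$\Delta$-orientation} directs the edges so that no node has more than $\Delta$ out-edges. Rooting each forest shows that a graph of arboricity $\alpha$ has an $\alpha$-orientation.

Brodal and Fagerberg~\cite{bf99} asked how to keep such an orientation, approximately, in a changing graph. The graph starts empty and undergoes a sequence $U$ of edge insertions and deletions. The sequence is \emph{arboricity $\alpha$-preserving}: the arboricity never exceeds $\alpha$. A $\Delta$-orientation must be available after each update. The cost is the number of \emph{flips}, that is, reversals of existing edges.

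\subsection{Prior Work on Dynamic Edge Orientation}

The algorithm of~\cite{bf99}, which we call \BF, has a threshold $\Delta$. It directs each new edge arbitrarily. Then, as long as some node has out-degree above $\Delta$, it \emph{resets} that node by flipping all of its out-edges. It takes constant time per flip and per update, apart from $O(\Delta)$ time to locate a deleted edge if no pointer to it is supplied.

Brodal and Fagerberg proved an amortized bound of $O(\log n)$ flips for $\Delta=O(\alpha)$. Kowalik~\cite{kow07} obtained $O(1)$ flips for $\Delta=O(\alpha\log n)$, and He, Tang, and Zeh~\cite{htz14} interpolated between these bounds. Worst-case guarantees were studied in~\cite{kkps14,bb20}.

For $\Delta=O(\alpha)$, Hiken and Wein~\cite{hw26} broke the logarithmic barrier. They constructed sequences of $(5\alpha-2)$-orientations with $O(\alpha\log\log n)$ amortized flips. Two papers have since improved on this.
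\begin{enumerate}
\item Dhulipala~\cite{dhu26} removed the factor $\alpha$. On simple graphs his bound is $O(1+\log(1+\log(n/\alpha)))$.
\item Marques Domingues, Erman, Nguyen, and Solomon~\cite{dens26} obtained, for every $k\ge1$, out-degree $C_k\alpha$ with $C_k\log^{(k+1)}n$ flips, and out-degree $C_k\alpha\log^{(k+1)}n$ with $C_k$ flips. Here $C_k=2^{2^{O(k)}}$.
\end{enumerate}
Thus, when $\Delta$ is a fixed multiple of $\alpha$, the best known bound is a fixed iterate of the logarithm. Lower bounds are known for out-degree exactly $\alpha$~\cite{bf99}. As noted in~\cite{hw26,dens26}, no superconstant lower bound was known once a constant factor of slack is allowed.

\subsection{Applications of Dynamic Edge Orientation}

A $\Delta$-orientation answers an adjacency query by a scan of two lists of length at most $\Delta$~\cite{bf99}. Neiman and Solomon~\cite{ns13} showed that maintaining a $\Delta$-orientation in amortized time $T$ yields a dynamic maximal matching in amortized time $O(\Delta+T)$. Many further applications are surveyed in~\cite{hw26}.

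\subsection{The Main Question}

The bounds above leave open the following question, which goes back to~\cite{bf99}.

\begin{que*}
Can an $O(\alpha)$-orientation be maintained with $O(1)$ amortized flips? If not, how many flips are needed?
\end{que*}

\subsection{Our Results}

As in~\cite{hw26}, graphs may have parallel edges. We also treat simple graphs, for which the right size parameter is slightly different. Put $\nu=n$ for general graphs and $\nu=n/\alpha$ for simple graphs (where we assume $\alpha\le n$), and let
\[ d=\max\{1,\ \log^*\nu-\log^*(\Delta/\alpha)\}. \]

\begin{thm}\label{thm:upper}
There is an absolute constant $c_0$ such that the following holds. Let $\G$ be an initially empty graph on $n$ nodes that undergoes an arboricity $\alpha$-preserving update sequence $U$, and let $\Delta\ge c_0\alpha$. Then \BF\ with threshold $\Delta$ performs at most $|U|\cdot2^{O(d)}$ flips. In particular, $\G$ has a sequence of $O(\alpha)$-orientations with $|U|\cdot 2^{O(\log^* n)}$ flips in total.
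\end{thm}

The function $2^{O(\log^* n)}$ grows more slowly than $\log^{(k)}n$ for every fixed $k$. Our second theorem shows that it is optimal up to the constant in the exponent.

\begin{thm}\label{thm:lower}
There is an absolute constant $c_1$ such that the following holds, both for general and for simple graphs. Let $\Delta\ge\alpha\ge1$ and suppose $d\ge c_1$. Then there is a nonempty arboricity $\alpha$-preserving update sequence $U$ on $n$ nodes, starting and ending with the empty graph, for which every sequence of $\Delta$-orientations has $\Omega(|U|\cdot 2^{d})$ flips. In particular, any constant out-degree on dynamic forests requires $\Omega(2^{\log^* n})$ amortized flips.
\end{thm}

So the answer to the first question is negative, and even $(\log^* n)^{O(1)}$ flips are too few. The theorems also locate the point at which a constant number of flips becomes possible.

\begin{cor}
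For $1\le k<\log^* n$, out-degree $O(\alpha\log^{(k)}n)$ can be maintained with $2^{O(k)}$ amortized flips. On forests, $O(1)$ amortized flips are achievable if and only if $\Delta=\Omega(\log^{(k)}n)$ for some fixed $k$.
\end{cor}

The applications above give the following.

\begin{cor}
Under an arboricity $\alpha$-preserving update sequence, there are deterministic data structures with amortized update time $O(\alpha)+2^{O(\log^* n)}$ that maintain a maximal matching and that answer adjacency queries in $O(\alpha)$ time.
\end{cor}

We do not determine the base of the exponent. We also make no attempt to optimize $c_0$, which is much larger than the explicit constants in~\cite{hw26,dhu26}. Our upper bound is amortized, whereas the offline bounds of~\cite{dens26} hold at every update.

\subsection{Notation}

Logarithms have base $2$, and $0\log0=0$. Let $\tow(0)=1$ and $\tow(j+1)=2^{\tow(j)}$, and let $\log^*x$ be the least $j$ with $\tow(j)\ge x$. We write $[m]=\{1,\dots,m\}$. Each insertion creates a new edge, even if its endpoints were adjacent before. All constants hidden in asymptotic notation are absolute.

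\section{Technical Overview}\label{sec:overview}

\subsection{From flips to weights}

We analyze \BF\ directly, without first building an offline orientation. We view a run of \BF\ as a sequence of resets, as in the flipping game of Kaplan and Solomon~\cite{ks18}. Number the resets $1,\dots,m$, and let $A_v$ be the set of resets of $v$. An edge $uv$ flips exactly when its tail is reset, so its flips alternate between $A_u$ and $A_v$. The upper bound rests on a statement about alternating sets that involves no graph.

Call the elements of $[m]$ \emph{slots}. For $1\le\tau<m$, the \emph{cut} $\tau$ is the boundary between slots $\tau$ and $\tau+1$. An \emph{alternating set} for $A_1,A_2\subseteq[m]$ is a set $Q=\{t_1<\dots<t_a\}$ of slots, called \emph{units}, which are \emph{owned} alternately by $A_1$ and $A_2$. Each unit must belong to its owner. A cut $\tau$ is \emph{inside} $Q$ if $t_1\le\tau<t_a$.

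\begin{thm}[Synchronization]\label{thm:sync}
There is an absolute constant $\gamma_0$ such that for all $m\ge2$ and $\gamma\ge\gamma_0$ there are a number $K=2^{O(\max\{1,\,\log^*m-\log^*\gamma\})}$ and nonnegative weights $y_A(\tau)$, for $A\subseteq[m]$ and cuts $\tau$, with the following properties.
\begin{enumerate}
\item $\sum_\tau y_A(\tau)\le\gamma|A|$ for every $A$.
\item For all $A_1,A_2$ and every alternating set $Q$ for them,
\[ \sum_{\tau\text{ inside }Q}\min\{y_{A_1}(\tau),y_{A_2}(\tau)\}\ge|Q|-K. \]
\end{enumerate}
\end{thm}

We call the sum in item 2 the \emph{overlap}. At a fixed cut, the minima of all current edges add up to at most $\alpha$ times the total weight there, because the graph has an $\alpha$-orientation. Hence there are at most $\gamma\alpha m$ flips, plus $K$ per edge. Each reset flips more than $\Delta$ edges, so for $\Delta\ge2\gamma\alpha$ the first term accounts for at most half of all flips.

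\subsection{Constructing the weights}

\paragraph{Rounds.} Build a binary tree over the slots. If both sets have elements in both halves of a tree node, then each set can identify the midpoint of that node without knowing the other set. If this never happens, the units of $Q$ hang off a single root-to-leaf path, one per level. On either side of the leaf, we relabel each slot by the level at which it leaves the path. This gives the same problem with about $\log m$ labels. We call this step a \emph{round}, and we call the resulting labelings \emph{clocks}. After $r=\log^*m+O(1)$ rounds only three labels remain.

\paragraph{Catalogs.} The clock that arises depends on both sets, and a single set cannot afford to prepare for every clock. Each set therefore keeps a \emph{catalog} of clocks. A clock outside the catalog is broken into intervals on which it agrees with catalog entries. Every entry has a potential, and a round increases the total potential by only a constant factor. We use two kinds of catalogs.
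\begin{itemize}
\item A \emph{rich} catalog works for any set, but costs $2^{O(r)}$ per element.
\item A \emph{lean} catalog is for sets of size at most $H=2^{O(r)}$, and costs $O(\log H)$ per element over all rounds together.
\end{itemize}
An entropy argument shows that $a$ units have overlap $\Omega(a\log(a/2^{O(r)}))$. Taking $a$ polynomially related to $H$ and dividing the weights by $\log H$ gives constant cost per element. Rich catalogs are then used only on sparse samples of the sets, where their cost is negligible.

\paragraph{Origins of the ideas.} A binary hierarchy over time and the log sum inequality are central to Hiken and Wein~\cite{hw26}. The idea of recursing with depth as the new time axis, using several named copies of each node, appears in~\cite{dens26}, where it is applied to orientations. Our relabeling step resembles deterministic coin tossing~\cite{cv86}, and Theorem~\ref{thm:sync} is in the spirit of locally consistent parsing and string synchronizing sets~\cite{msu97,kk19}. We also use heavy paths~\cite{st83} and a block hierarchy in the style of~\cite{as87}.

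\subsection{The lower bound}

The lower bound runs a round backwards. We read the time steps of a hard instance as the levels of a tree, and we use an Euler tour of that tree as the new time axis. The tour passes each ancestor of a leaf twice, so the number of alternations on every edge nearly doubles. The size of the instance grows by one exponential. A suitable lift of the graph keeps it a forest at all times. The construction is similar in flavor to the recursive lower bounds for Davenport--Schinzel sequences~\cite{hs86}.

\subsection{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:clocks} defines clocks.
\item Sections~\ref{sec:rich} and~\ref{sec:lean} construct rich and lean catalogs.
\item Section~\ref{sec:sync} proves Theorem~\ref{thm:sync}, and Section~\ref{sec:flips} derives Theorem~\ref{thm:upper}.
\item Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own.
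\end{itemize}

\section{Clocks}\label{sec:clocks}

Fix $m\ge2$ and a number of rounds $r\ge1$. Let $L_0=m+1$ and $L_{i+1}=\lceil\log L_i\rceil+1$. Then $3\le L_i\le2^{L_{i+1}}$, and induction gives
\begin{equation}\label{eq:L}
L_i\le\tow(\log^*m-i)+4\quad\text{for } i\le\log^*m,
\qquad L_i=3\quad\text{for } i\ge\log^*m+2.
\end{equation}

A \emph{dyadic interval} of level $\ell$ is a set of integers $[j2^\ell,(j+1)2^\ell)$. The dyadic subintervals of $[0,2^{\lceil\log L_i\rceil})$ form the round-$i$ \emph{label tree}. Let $\lev(p,z)$ be the level of the smallest dyadic interval containing the labels $p$ and $z$. The \emph{groups around} $z$ are the sets $\{p:\lev(p,z)=\ell\}$. They are $\{z\}$ and the siblings of the nodes on the path from $z$ to the root.

Let $f$ be a monotone (nondecreasing or nonincreasing) map from an interval $J$ of slots to labels. For $x\in J$ put
\[ f^x(t)=\lev(f(t),f(x)). \]
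The \emph{spines} of $f$ are $f^{\min J}$ and $f^{\max J}$.

\begin{lem}\label{lem:spine}
Let $J'\subseteq J$ be an interval lying weakly on one side of $x\in J$, and let $x'$ be its end nearest to $x$. On $J'$ we have $f^x=\max\{f^x(x'),f^{x'}\}$, and this function is monotone. Hence $J'$ splits into two possibly empty intervals, such that $f^x$ is constant on one and agrees with a spine of $f|_{J'}$ on the other.
\end{lem}
\begin{proof}
Let $t\in J'$. The label $f(x')$ lies between $f(x)$ and $f(t)$, so any dyadic interval containing the latter two contains it. Conversely, the smallest dyadic intervals containing $\{f(x),f(x')\}$ and $\{f(x'),f(t)\}$ are nested, and the larger contains all three labels. This proves the formula. Applying it to subintervals of $J'$ shows that $f^x$ and $f^{x'}$ do not decrease as $t$ moves away from $x$.
\end{proof}

\begin{defi}[Clock]
A \emph{round-$0$ clock} is the identity map on an interval of slots. A \emph{round-$(i+1)$ clock} is the restriction of $f^x$ to an interval lying weakly on one side of $x$, where $f$ is a round-$i$ clock and $x$ is in its domain.
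\end{defi}

Round-$i$ clocks are monotone, take values below $L_i$, and remain round-$i$ clocks when restricted to subintervals.

Suppose a clock $f$ takes values in both children of a node $D$ of the label tree. The \emph{crossing} of $D$ is the unique cut $\tau$ for which $f(\tau)$ and $f(\tau+1)$ lie in different children of $D$. Distinct nodes have distinct crossings. Restricting $f$ does not move a crossing, provided both children are still met.

\section{Rich catalogs}\label{sec:rich}

\begin{defi}[Closed catalog]
A \emph{catalog} is a finite collection of \emph{entries}. Each entry is a round-$i$ clock, for some $i\le r$, with a \emph{potential} $\varphi\ge1$. The catalog is \emph{closed} if for every entry $f$ of round $i<r$ and potential $\varphi$, and every $x$ in its domain, the domain can be partitioned into intervals such that:
\begin{enumerate}
\item on each interval, $f^x$ is constant or agrees with an entry of round $i+1$;
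\item the potentials of the intervals sum to at most $100\varphi$, where a constant interval has potential $1$ and any other interval has the potential of its entry.
\end{enumerate}
\end{defi}

Fix a nonempty $A\subseteq[m]$. A \emph{cell} is an interval $[t,t']$, where $t<t'$ are consecutive elements of $A$. A round-$i$ \emph{segment} is a nonconstant restriction of a round-$i$ entry to a cell contained in its domain. Equal segments of the same round are counted once.

\begin{lem}\label{lem:rich}
There is a closed catalog that contains the identity on $[m]$ as a round-$0$ entry of potential $2^{O(r)}$, and that has at most $|A|\cdot2^{O(r\log^2L_r)}$ segments.
\end{lem}

We call it the \emph{rich catalog} of $A$, and we call the identity its \emph{initial entry}.

\begin{proof}
\textbf{Blocks.} Let $N=|A|$, let $s^*$ be a large absolute integer, and put
\[ s_0=\max\{s^*,L_r\},\qquad s_{k+1}=2^{\lceil s_k^{1/3}\rceil},\qquad b_k=2^{rs_k}\ \ (k\ge0),\qquad b_{-1}=1. \]
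For large $s^*$ we have $s_{k+1}\ge s_k^2$ and $s_{k+2}\ge2^{s_k}$, and so $s_{2r}\ge L_0>N$. Hence the least $k^*\ge0$ with $b_{k^*}\ge N$ satisfies $k^*\le2r$.

Partition $[m]$ into $N$ intervals that each contain one element of $A$. These are the blocks of \emph{tier} $-1$. Merge them $b_k$ at a time, from left to right, to get the $n_k=\lceil N/b_k\rceil$ blocks of tier $k$. The tiers are nested, and tier $k^*$ has the single block $[m]$.

\medskip\noindent\textbf{Tilings.} Fix a tier $k\ge0$, and abbreviate
\[ s=s_k,\qquad \lambda=3s,\qquad \kappa=\lceil\log\lambda\rceil^2,\qquad T=2^\kappa\ge\lambda. \]
Call the blocks of tier $k-1$ \emph{sub-blocks}. In each block of tier $k$, build a binary tree of height at most $rs$ whose leaves are its sub-blocks in order. Its nodes are intervals of slots, which we call \emph{ranges}. A range of height $h$ has \emph{width} $2^{h/s}\in[1,2^r]$.

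For a range $D$, let $\C_0(D)$ consist of the identity on $D$. Let $\C_{i+1}(D)$ consist of the restrictions to $D$ of spines of clocks in $\C_i(D')$, over all ranges $D'\supseteq D$. We call these clocks \emph{standard}. Restricting a standard clock to a smaller range gives a standard clock. A member of $\C_i(D)$ is determined by $i$ nested ranges containing $D$ and $i$ choices of an end. Therefore
\begin{equation}\label{eq:standard}
\sum_{i\le r}|\C_i(D)|\le\sum_{i\le r}2^i\binom{rs+i}{i}=2^{O(r\log s)}.
\end{equation}

A \emph{tiling} of a round-$i$ clock $f$ is a partition of its domain into ranges, called \emph{tiles}, with the following property: on each tile $D$ that is not a sub-block, $f$ is constant or belongs to $\C_i(D)$. The width of a union of tiles is the sum of their widths.

\begin{clm}\label{clm:tile}
\leavevmode
\begin{enumerate}
\item A range $D$ of width $w$ containing a sub-block $B$ can be partitioned into ranges, one of which is $B$, of total width at most $\lambda w$.
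\item If a round-$i$ clock $f$ has a tiling of width $w$, and a round-$(i+1)$ clock $f'$ is the maximum of a constant and a spine of $f$, then $f'$ has a tiling of width at most $\lambda w$.
\item Every round-$i$ clock whose domain is a block of tier $k$ has a tiling of width at most $2^r\lambda^i$.
\end{enumerate}
\end{clm}
\begin{proof}
For item 1, take $B$ and the siblings along the path from $B$ to $D$. If $D$ has height $h$, their total width is at most $1+\sum_{j<h}2^{j/s}\le(1+s/\ln2)\,2^{h/s}\le\lambda w$.

For item 2, consider a tile $D$. By Lemma~\ref{lem:spine}, $f'|_D$ is the maximum of a constant and a spine $f''$ of $f|_D$. Keep $D$ if it is a sub-block or if $f$ is constant on it. Otherwise $f''\in\C_{i+1}(D)$. Then $D$ splits into an interval where $f'$ is constant and an interval where $f'=f''$. Apply item 1 with a sub-block containing a slot next to the boundary between these intervals. Each of the other resulting ranges lies within one of the two intervals.

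For item 3, the block itself is a tile when $i=0$. By Lemma~\ref{lem:spine}, a round-$(i+1)$ clock on the block is the maximum of a constant and a spine of a round-$i$ clock on the block. So item 2 gives the induction step.
\end{proof}

\noindent\textbf{Entries.} Let $f$ be a clock and let $Z'\subseteq Z$ be intervals in its domain. The set $Z\setminus Z'$ consists of at most two intervals. On each, take the spine of the restriction of $f$ from the end adjacent to $Z'$. We call these clocks the \emph{flanks} of $(f,Z,Z')$. By Lemma~\ref{lem:spine}, for every $x\in Z'$ the set $Z\setminus Z'$ splits into at most two intervals where $f^x$ is constant and at most two where it agrees with a flank.

Every entry of tier $k\ge0$ comes with a tiling, whose width we call the width of the entry. We define the tiers from the top down. There are three kinds of entries.
\begin{enumerate}
\item \emph{Seeds.} The only seed of tier $k^*$ is the identity on $[m]$. For $k<k^*$, the seeds of tier $k$ are clocks on blocks of tier $k$ that come from tier $k+1$. They are its standard clocks of rounds at most $r$ on such blocks, and the restrictions of its entries to those tiles that are such blocks. By Claim~\ref{clm:tile}(3), seeds have width at most $(2\lambda)^r$.
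\item \emph{Standard flanks.} For each range $D$, each $f\in\C_i(D)$ with $i<r$, and each sub-block $B\subseteq D$, we add the flanks of $(f,D,B)$. By Claim~\ref{clm:tile}(1) and (2), their width is at most $\lambda^2$ times that of $D$.
\item \emph{Children.} Each entry $f$ of tier $k$ and round $i<r$ has a \emph{split tree}. Its nodes are runs of consecutive tiles, and its root is the whole domain. A node $Z$ of width $w'$ with at least two tiles is divided into at most $2T$ runs, each of which is a single tile or has width at most $w'/T$. (Lay the tiles along $[0,w']$ and separate those whose interior contains a multiple of $w'/T$.) For each of these runs $Z'$, we add the flanks of $(f,Z,Z')$ as children of $f$. By Claim~\ref{clm:tile}(2), their width is at most $\lambda w'$.
\end{enumerate}
If $f$ has width $w$, the internal nodes at depth $j$ of its split tree are disjoint and have width at most $w/T^j$. Finally, the entries of tier $-1$ are all clocks of rounds at most $r$ whose domain lies within a block of tier $-1$.

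\medskip\noindent\textbf{Potentials.} Entries of tier $-1$ have potential $\Phi_{-1}=1$. An entry of tier $k\ge0$ and width $w$ has potential $2w^{1/\kappa}\Phi_{k-1}$, where we define $\Phi_k=2(2\lambda)^{r/\kappa}\Phi_{k-1}$. Thus seeds of tier $k$ have potential at most $\Phi_k$. We have $\Phi_k/\Phi_{k-1}\le2^{1+2r/\log s_k}$. Since $k^*\le2r$ and $\sum_k1/\log s_k=O(1)$, the initial entry has potential at most $\Phi_{k^*}=2^{O(r)}$.

\begin{clm}
The catalog is closed.
\end{clm}
\begin{proof}
We use induction on the tier. In tier $-1$, splitting the domain at $x$ gives at most two entries of potential $1$.

Let $f$ have tier $k\ge0$, round $i<r$, width $w$, and potential $\varphi=2w^{1/\kappa}\Phi_{k-1}$. Follow its split tree down to the tile $D$ containing $x$. The step from depth $j$ to depth $j+1$ leaves behind at most two constant intervals and at most two intervals that agree with children. Each such child has potential at most $\lambda^{1/\kappa}2^{-j}\varphi\le2^{1-j}\varphi$. Also $1\le2^{-j}\varphi$, because $w/T^j\ge1$. So the intervals outside $D$ have total potential at most $\sum_j6\cdot2^{-j}\varphi\le12\varphi$.

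It remains to partition $D$. If $f$ is constant on $D$, one interval suffices. If $D$ is a sub-block, then $f|_D$ is an entry of tier $k-1$ with potential at most $\Phi_{k-1}$. Induction gives a partition of total potential at most $100\Phi_{k-1}\le50\varphi$.

Otherwise $f|_D\in\C_i(D)$. Let $B$ be the sub-block containing $x$. Then $f|_B$ is standard, so $B$ again costs at most $50\varphi$. The rest of $D$ is covered by two constant intervals and two standard flanks. These flanks have width at most $\lambda^2w$, and hence potential at most $4\varphi$ each. The total is at most $72\varphi$ in every case.
\end{proof}

\begin{clm}
The catalog has at most $N\cdot2^{O(r\log^2L_r)}$ segments.
\end{clm}
\begin{proof}
Let $\rho_k$ be the number of seeds of tier $k$. By~\eqref{eq:standard}, this tier has at most $n_{k-1}2^{O(r\log s)}$ standard flanks. Seeds and standard flanks have width at most $2^r\lambda^{r+1}$.

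Consider an entry of width $w$. The squared widths of the internal nodes of its split tree sum to at most $\sum_jw^2/T^j\le2w^2$. So the squared widths of its children sum to at most $8T\lambda^2w^2$. Every tile has width at least $1$, and there are at most $r$ generations of children. Hence the entries of tier $k$ have at most $(\rho_k+n_{k-1})2^{O(r\kappa)}$ tiles in total.

Now take a segment of an entry of tier $k$. If its cell lies in one sub-block, it is also a segment of a seed of tier $k-1$. (This cannot happen for $k=0$.) Otherwise, it is the unique cell that meets some two adjacent sub-blocks. If these lie in different tiles, charge the segment to the left tile. If not, the segment comes from a standard clock on the lowest range containing both, and each range plays this role for at most one cell.

Let $\sigma_k$ be the number of segments of tier $k$ whose cells meet two sub-blocks. The total number of segments is at most $\sum_k\sigma_k$. Using~\eqref{eq:standard} again, there is $\chi_k=2^{O(r\log^2s_k)}$ with
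\[ \sigma_k\le(\rho_k+n_{k-1})\chi_k\quad(k\ge0),\qquad \rho_{k-1}\le(\rho_k+n_{k-1})\chi_k\quad(k\ge1). \]
For $k\ge1$ we have $\log^2s_k=O(s_{k-1}^{2/3})$. So for large $s^*$ we get $2\chi_k\le b_{k-1}^{1/2}$, and also $b_{k-1}\ge4b_{k-2}^2$.

We claim that $\rho_k\le n_{k-1}$ for all $0\le k\le k^*$. This holds for $k=k^*$. If it holds for some $k\ge1$, then, using $N>b_{k-1}$,
\[ \max\{\rho_{k-1},\sigma_k\}\le2n_{k-1}\chi_k\le n_{k-1}b_{k-1}^{1/2}\le\frac{2N}{b_{k-1}^{1/2}}\le n_{k-2}. \]
Therefore $\sum_k\sigma_k\le k^*N+2N\chi_0$, and $\chi_0=2^{O(r\log^2L_r)}$.
\end{proof}
This completes the proof of Lemma~\ref{lem:rich}.
\end{proof}

\begin{defi}[Marks]
A segment of round $i<r$ \emph{marks} one cut in round $i$: the crossing of the smallest dyadic interval containing the labels of the two ends of its cell. A segment of round $r$ marks, in round $r$, every cut at which its value changes.
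\end{defi}

Each segment marks fewer than $L_r$ cuts, so there are at most $|A|\cdot2^{O(r\log^2L_r)}$ marks. We will use the following property.
\begin{equation}\label{eq:mark}
\parbox{0.85\textwidth}{If an entry of round $i<r$ maps elements of $A$ into both children of a node $D$ of the label tree, then the crossing of $D$ is marked in round $i$.}
\end{equation}
Indeed, the cell that contains this crossing has its ends in different children of $D$.

\section{Lean catalogs}\label{sec:lean}

Put
\[ \theta_i=2^{r-i},\qquad M=4^r,\qquad g(p,p')=(p+p')\log(p+p')-p\log p-p'\log p'. \]
The elementary properties of $g$ that we need are listed in Appendix~\ref{app}.

Let $H\ge2$, and let $A\subseteq[m]$ have at most $H$ elements. An entry of the \emph{lean catalog} of $A$ is a round-$i$ clock $f$ together with an integer \emph{mass} $\mu(p)\in[0,\theta_i]$ for each label $p$. The mass is zero outside the image of $f$. We write $\mu(D)$ for the mass of a set of labels and $|\mu|$ for the total mass. The potential of the entry is $\max\{1,|\mu|\}^{1/16}$. The \emph{initial entry} is the identity on $[m]$, with mass $1$ on each element of $A$.

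Every entry of round $i<r$ with $|\mu|\ge M$ is \emph{expanded}, as follows.
\begin{enumerate}
\item For each node of the label tree whose two children have masses $p,p'\ge\theta_{i+1}$, add $g(p,p')$ to the round-$i$ \emph{weight} of its crossing. We say that this node \emph{pays}.
\item At each internal node, call a child of maximum mass \emph{heavy} and the other child \emph{light}. This partitions the label tree into heavy paths. A heavy path is \emph{big} if its top node has mass at least $M$.
\item For each big path $P$, with top $D$ and bottom label $z$, do the following.
\begin{enumerate}
\item The \emph{groups of $P$} are the groups around $z$ that lie in $D$.
\item Split the interval $f^{-1}(D)$ into the part where $f<z$ and the part where $f\ge z$. On each nonempty part, create an entry of round $i+1$ with the clock $t\mapsto\lev(f(t),z)$.
\item Each group $G$ of $P$ on that side of $z$ becomes a single label of the new entry. Give that label mass $\min\{\theta_{i+1},\mu(G)\}$.
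\end{enumerate}
\end{enumerate}
The two entries created for $P$ have total mass at most $\mu(D)$. In particular, no entry has mass above $H$.

\begin{lem}\label{lem:lean}
The total weight, over all rounds and cuts, is $O(|A|\log H)$.
\end{lem}
\begin{proof}
Call a label of a round-$i$ entry \emph{full} if its mass is $\theta_i$. Summing over the entries of round $i$, let $N_i$ be the total mass, $Z_i$ the total mass of full labels, and $E_i$ the sum of $|\mu|\log|\mu|$.

\begin{clm}\label{clm:entropy}
The weight added in round $i<r$ is at most $E_i-E_{i+1}+(\log H+2)Z_{i+1}$.
\end{clm}
\begin{proof}
Consider an expanded entry. Assign to each internal node of the label tree the value of $g$ at the masses of its children, and to each leaf $p$ the value $\mu(p)\log\mu(p)$. These terms are nonnegative. Over the subtree of any node $D$ they sum to $\mu(D)\log\mu(D)$.

Let $P$ be a big path. Let $k_0,k_1,\dots$ be the masses, from the bottom up, of its groups of mass below $\theta_{i+1}$, and let $\omega_P$ be their sum. The terms inside these groups sum to $\sum_jk_j\log k_j$. For $j\ge1$, the parent of the $j$-th group has a term of at least $g(k_j,k_0+\dots+k_{j-1})$. By~\eqref{eq:telescope}, all these terms add up to at least $\omega_P\log\omega_P$. None of them belongs to a paying node, and different big paths use different terms. So the entry adds weight at most
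\[ |\mu|\log|\mu|-\sum_P\omega_P\log\omega_P. \]

The entries created for $P$ have total mass $\omega_P+\zeta_P\le H$, where $\zeta_P$ is the mass of their full labels. They contribute to $E_{i+1}$ at most
\[ (\omega_P+\zeta_P)\log(\omega_P+\zeta_P)\le\omega_P\log\omega_P+(\log H+2)\zeta_P. \]
Sum over all paths and entries. Entries that are not expanded add no weight and create no entries.
\end{proof}

\begin{clm}\label{clm:mass}
For $i<r$ we have $N_{i+1}\le(1+1/r)N_i-Z_i/2$.
\end{clm}
\begin{proof}
Consider an expanded entry and the groups of its big paths. Those of mass at least $M$ are tops of other big paths. The remaining ones partition the labels.

The lowest nodes of mass at least $M$ on the big paths are pairwise disjoint. So there are at most $|\mu|/M$ big paths. The groups of mass at least $M$ therefore pass on at most $\theta_{i+1}|\mu|/M\le|\mu|/r$ to the next round.

Any other group passes on at most its own mass. If it contains a full label, then its mass is at least $\theta_i=2\theta_{i+1}$, so it passes on at most half of its mass. Entries that are not expanded pass on nothing.
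\end{proof}

Claim~\ref{clm:mass} gives $N_i\le e|A|$ for all $i$. Summing that claim gives $\sum_{i<r}Z_i\le2(1+e)|A|$, and $Z_r\le N_r\le e|A|$. Since $E_0\le|A|\log H$, the lemma follows by summing Claim~\ref{clm:entropy}.
\end{proof}

\section{Synchronization}\label{sec:sync}

Let $A_1,A_2\subseteq[m]$ be nonempty, and give each a catalog, either rich or lean. If the catalog of $A_j$ is lean, let $y^i_j(\tau)$ be the round-$i$ weight of $\tau$. If it is rich, let $y_j^i(\tau)$ be $\infty$ when $\tau$ is marked in round $i$, and $0$ otherwise. Put $y_j=\sum_iy_j^i$ and
\[ \Gamma_i=4M\,(2\cdot100^2)^{r-i}. \]
Note that $\Gamma_0=2^{O(r)}$. The next lemma is the core of the upper bound.

\begin{lem}\label{lem:overlap}
Suppose that $L_r=3$ or that both catalogs are rich. Let $\varphi_1,\varphi_2$ be the potentials of the initial entries. Then every alternating set $Q$ for $A_1,A_2$ satisfies
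\[ \sum_{\tau\text{ inside }Q}\min\{y_1(\tau),y_2(\tau)\}\ge\frac{|Q|}{5}\log\frac{|Q|}{\Gamma_0\varphi_1\varphi_2}. \]
\end{lem}
\begin{proof}
A round-$i$ \emph{piece} is a pair $(f,Q)$. Here $f$ is a round-$i$ clock, and $Q$ is an alternating set in its domain with at most $2\theta_i$ units per label. The piece \emph{fits} a round-$i$ entry of the catalog of $A_j$ if $f$ is a restriction of the clock of that entry. For a lean catalog we also require that, at each label, $A_j$ owns at most as many units as the mass of that label.

The units whose labels lie in a given interval are consecutive in $Q$. If there are $p$ of them, each set owns $\lfloor p/2\rfloor$ or $\lceil p/2\rceil$.

\begin{clm}\label{clm:split}
Let $(f,Q)$ be a piece of round $i<r$ with $|Q|>2M$ that fits an entry of potential $\varphi$. Let $x\in Q$, and let $Q'\subseteq Q$ be an alternating set, with the same owners, that has at most $2\theta_{i+1}$ units per value of $f^x$. Then the domain of $f$ can be partitioned into intervals with potentials summing to at most $100\varphi$, where each interval $I$ is of one of two types:
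\begin{enumerate}
\item $|Q'\cap I|\le2M$, and $I$ has potential $1$;
\item $(f^x|_I,Q'\cap I)$ is a round-$(i+1)$ piece that fits an entry, and $I$ has the potential of that entry.
\end{enumerate}
\end{clm}
\begin{proof}
For a rich catalog this follows from closedness, since a constant interval contains at most $2\theta_{i+1}\le2M$ units of $Q'$.

For a lean catalog, fitting gives $|\mu|\ge M$, so the entry is expanded. Let $D_0\supset D_1\supset\cdots$ be the tops of the heavy paths $P_0,P_1,\dots$ met by the path from the root to $f(x)$. Then $\mu(D_k)\le|\mu|/2^k$. We partition the slots according to their labels.

Suppose $P_k$ is big, and let $z$ be its bottom label. If $f(x)=z$, take all labels of $D_k$. Otherwise take those outside the parent of $D_{k+1}$. In both cases, the labels taken form groups of $P_k$ that are also groups around $f(x)$, at the same levels. They give at most two intervals of slots, and on each $f^x$ agrees with an entry created for $P_k$. In such a group $G$, the set in question owns at most $\min\{\theta_{i+1},\mu(G)\}$ units of $Q'$. So these intervals have type 2.

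If $f(x)\ne z$, then $f^x$ is constant on the slots with labels in the sibling of $D_{k+1}$. These form an interval of type 1. If $P_{k+1}$ is big, we continue with it. Otherwise $\mu(D_{k+1})<M$, so $f^{-1}(D_{k+1})$ has type 1 and we stop.

Each big $P_k$ accounts for at most four intervals, each of potential at most $(|\mu|/2^k)^{1/16}$. Their total is at most $4\varphi/(1-2^{-1/16})<100\varphi$.
\end{proof}

Define the \emph{credit} of a round-$i$ piece $(f,Q)$ as
\[ \operatorname{cr}(f,Q)=\sum_{i'\ge i}\ \sum_{\tau:\,f(\tau)\ne f(\tau+1)}\min\{y_1^{i'}(\tau),y_2^{i'}(\tau)\}. \]
Suppose the piece fits entries of the two catalogs with potentials $\psi_1$ and $\psi_2$. Put $a=|Q|$ and $\Lambda=\Gamma_i\psi_1\psi_2$. We show that
\begin{equation}\label{eq:credit}
5\operatorname{cr}(f,Q)\ge a\log(a/\Lambda).
\end{equation}
The lemma is the case in which $f$ is the identity on $[\min Q,\max Q]$.

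We use induction on $r-i$, and then on $a$. We may assume $a>\Lambda\ge4M\ge16$, since otherwise the right side is not positive.

\medskip\noindent\textbf{The last round.} If $i=r$, there are at most two units per label. So $L_r>3$, and both catalogs are rich. Some cut at which $f$ changes has at least two units on each side. This cut lies in a cell of $A_1$ and in a cell of $A_2$, both contained in the domain of $f$. Both catalogs mark it in round $r$, and the credit is infinite.

\medskip\noindent\textbf{Splitting the piece.} Let $i<r$. Walk down the label tree, always moving to a child with at least as many units as its sibling. We arrive at the label $f(x)$ of some unit $x$. From each group around $f(x)$ that has more than $2\theta_{i+1}$ units, remove either all of its units or all but the first, whichever is an even number.

Let $k_0\le2\theta_i$ be the number removed from $\{f(x)\}$. Let $G_1,\dots,G_h$ be the other affected groups, from the bottom up, and let $k_j$ be the number removed from $G_j$. The remaining set $Q'$ is still alternating, and it has at most $2\theta_{i+1}$ units per value of $f^x$. Write $a'=|Q'|$. We collect credit from three sources.

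\emph{(a) Crossings.} Let $G_j$ and its sibling contain $p_j$ and $p_j'$ units of $Q$, so $p_j'\ge p_j>2\theta_{i+1}$. Each set owns at least $\max\{\theta_{i+1},p_j/3\}$ units in $G_j$, and at least $\max\{\theta_{i+1},p_j'/3\}$ in the sibling. So the crossing of their parent has round-$i$ weight at least $g(p_j,p_j')/3$ in a lean catalog. In a rich catalog it is marked, by~\eqref{eq:mark}. Moreover $p_j\ge k_j$ and $p_j'\ge\max\{k_j,\,k_0+\dots+k_{j-1}\}$. Hence the round-$i$ credit $X$ at these crossings satisfies
\begin{equation}\label{eq:X}
5X\ge\frac32\sum_{j\ge1}g(p_j,p_j')\ge\sum_{j\ge1}\bigl(g(k_j,k_0+\dots+k_{j-1})+k_j\bigr).
\end{equation}

\emph{(b) Removed units.} For $j\ge1$, the units removed from $G_j$, with $f$ restricted to $f^{-1}(G_j)$, form a smaller round-$i$ piece that fits the same two entries. By induction, five times its credit is at least $k_j\log(k_j/\Lambda)$.

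\emph{(c) Remaining units.} Apply Claim~\ref{clm:split} to both catalogs and take the common refinement of the two partitions. For an interval $I$ of the refinement, let $a_I=|Q'\cap I|$. Let $\Lambda_I$ be $\Gamma_{i+1}$ times the product of the potentials of the two intervals containing $I$. Then
\[ \sum_I\Lambda_I\le\Gamma_{i+1}(100\psi_1)(100\psi_2)=\Lambda/2. \]
If either containing interval has type 1, then $a_I\log(a_I/\Lambda_I)\le0$. Otherwise the induction hypothesis applies to the piece $(f^x|_I,Q'\cap I)$. By the log sum inequality, five times the total credit of these pieces is at least
\[ \sum_Ia_I\log(a_I/\Lambda_I)\ge a'\log(2a'/\Lambda). \]

The three sources use disjoint terms of $\operatorname{cr}(f,Q)$. Source (b) uses cuts interior to the disjoint intervals $f^{-1}(G_j)$. Sources (a) and (c) use cuts between different groups, (a) in round $i$ and (c) in later rounds.

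\medskip\noindent\textbf{Adding up.} Let $k=k_0+\dots+k_h$, so $a=a'+k$. By~\eqref{eq:telescope} and $g(a',k)\le a'+k$,
\[
a\log\frac a\Lambda\le a'\log\frac{2a'}\Lambda+k_0\log\frac{2k_0}\Lambda+\sum_{j\ge1}k_j\log\frac{k_j}\Lambda
+\sum_{j\ge1}\bigl(g(k_j,k_0+\dots+k_{j-1})+k_j\bigr).
\]
The second term is not positive, because $2k_0\le4\theta_i\le\Lambda$. The other three are covered by (c), (b), and~\eqref{eq:X}, respectively. This proves~\eqref{eq:credit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sync}]
Let $\delta=\max\{1,\log^*m-\log^*\gamma\}$. It suffices to obtain overlap at least $K$ inside every alternating set of exactly $K$ units. A longer set contains $\lfloor|Q|/K\rfloor$ disjoint runs of that length, and no cut is inside two of them.

\medskip\noindent\textbf{Case 1: $\log^*\gamma>\frac12\log^*m$.} Let $r\ge1$ be least with $L_r\le\log\gamma$. By~\eqref{eq:L}, $r\le\delta+O(1)=O(\log^*\gamma)$. Choose an integer $K=2^{O(r)}$ larger than $\Gamma_0$ times the square of the potential bound in Lemma~\ref{lem:rich}. Let $y_A$ equal $K$ on the marks of the rich catalog of $A$, and $0$ elsewhere. By Lemma~\ref{lem:overlap}, the two sets have a common mark inside any alternating set of $K$ units. The total weight per element is
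\[ K\cdot2^{O(r\log^2L_r)}=2^{O(\log^*\gamma\cdot(\log\log\gamma)^2)}, \]
which is at most $\gamma$ if $\gamma_0$ is large enough.

\medskip\noindent\textbf{Case 2: $\log^*\gamma\le\frac12\log^*m$.} Let $r=\log^*m+2=O(\delta)$, so $L_r=3$. Choose an integer $R=2^{O(r)}$ that is at least $\Gamma_0$ and that bounds, for every rich catalog, both the initial potential and the number of marks per element. Put $q=R^4$ and $H=q^4$. The initial potential of a lean catalog is then also at most $H^{1/16}=R$. So for any two catalogs, Lemma~\ref{lem:overlap} gives
\begin{equation}\label{eq:window}
|Q|\ge q\quad\Longrightarrow\quad\sum_{\tau\text{ inside }Q}\min\{y_1(\tau),y_2(\tau)\}\ge\frac{q\log q}{20}.
\end{equation}

For $A\subseteq[m]$, let $A'$ consist of every $q$-th element of $A$, and let $A''$ consist of every $H$-th element. Split each of $A$ and $A'$ into \emph{chunks} of $H$ consecutive elements, where the last chunk may be shorter. Every complete chunk of $A$ or $A'$ ends at an element of $A''$. Hence an interval that avoids $A''$ meets at most one chunk of $A$ and at most one chunk of $A'$. Let $\hat y_A$ be the sum of:
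\begin{enumerate}
\item the lean weights of all chunks of $A$, multiplied by $1/\log q$;
\item the lean weights of all chunks of $A'$, multiplied by $q/\log q$;
\item weight $q^3$ on each mark of the rich catalog of $A''$, if $A''\neq\emptyset$.
\end{enumerate}
By Lemma~\ref{lem:lean}, the first two parts have total weight $O(|A|)$. The third has total weight at most $q^3R|A|/H\le|A|$.

We now bound the overlap of $\hat y_{A_1}$ and $\hat y_{A_2}$ in runs of consecutive units of three lengths. A run \emph{meets} a set if the interval from its first to its last unit does.

A \emph{short} run has $2q$ units. Each set owns $q$ of them, so the run meets both $A_1'$ and $A_2'$. If it meets neither $A_1''$ nor $A_2''$, apply~\eqref{eq:window} to one chunk of $A_1$ and one chunk of $A_2$. This gives overlap at least $q/20$.

A \emph{medium} run consists of $4q$ short runs. We claim that it has overlap at least $q^2/20$ unless it meets both $A_1''$ and $A_2''$. Suppose, by symmetry, that it avoids $A_2''$. If at least $q$ of its short runs avoid $A_1''$, we are done. Otherwise at least $q$ of them meet $A_1''$. From these, pick alternately an element of $A_1''$ and an element of $A_2'$. This is an alternating set for $A_1''$ and a single chunk of $A_2'$. By~\eqref{eq:window}, the lean weights of this chunk on the marks of $A_1''$ inside the run sum to at least $q\log q/20$. So the overlap is at least $\min\{q^3,q^2/20\}=q^2/20$.

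A \emph{long} run consists of $2q$ medium runs, and so has $K=16q^3$ units. If $q$ of its medium runs have overlap at least $q^2/20$, the long run has overlap at least $q^3/20$. Otherwise, $q$ of them meet both $A_1''$ and $A_2''$. These give an alternating set of $q$ units for $A_1''$ and $A_2''$. By~\eqref{eq:window} there is a common mark inside it, which contributes $q^3$.

Thus every long run has overlap at least $K/320$. Take $y_A=320\,\hat y_A$. Its total weight is at most $\gamma_0|A|$ for a suitable absolute constant $\gamma_0$, and $K=2^{O(r)}$.
\end{proof}

\section{Bounding the number of flips}\label{sec:flips}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $b=1$ for general graphs and $b=\alpha$ for simple graphs, so that $\nu=n/b$. Take $c_0=\max\{12,4\gamma_0\}$. Apply Theorem~\ref{thm:sync} with $\gamma=\Delta/(4\alpha)$ and $m=\lceil c\nu^2\rceil$, where $c\ge2$ is an absolute constant. We always have $K\le2^{O(\log^*m)}=O(\sqrt m)$, so we can choose $c$ to ensure $K\nu\le m$. Also $K=2^{O(d)}$.

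Consider any finite initial part of the execution of \BF, with $N$ resets and $F$ flips. Group the resets into \emph{batches} of $b$ consecutive resets, and group the batches into \emph{phases} of $m$ consecutive batches. The last batch and phase may be incomplete.

We first discard repeated flips within a batch. Suppose an edge flips $j\ge1$ times in a batch. Keep its first flip if $j$ is odd, and discard all its other flips in that batch. This discards at most $2(j-1)$ flips. At each of the last $j-1$ flips, the other endpoint of the edge was reset earlier in the batch. A single reset flips at most $b-1$ such edges, because either $b=1$ or the graph is simple. So at most $2\alpha N$ flips are discarded overall. We discard an even number of consecutive flips each time, so the kept flips of an edge still alternate between its endpoints.

Fix a phase and regard its batches as slots. Let $A_v$ be the set of batches in which $v$ is reset. For an edge $e=uv$, the batches containing its kept flips form an alternating set $Q_e$ for $A_u$ and $A_v$. Let $G_\tau$ be the graph at the last reset of batch $\tau$. If the cut $\tau$ is inside $Q_e$, then $e$ belongs to $G_\tau$. Charging each edge of $G_\tau$ to its tail in an $\alpha$-orientation gives
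\[ \sum_{uv\in E(G_\tau)}\min\{y_{A_u}(\tau),y_{A_v}(\tau)\}\le\alpha\sum_vy_{A_v}(\tau). \]
Summing over $\tau$ and applying Theorem~\ref{thm:sync}, we get
\[ \sum_{e\text{ flipped in the phase}}(|Q_e|-K)\le\gamma\alpha\sum_v|A_v|. \]
The sum $\sum_v|A_v|$ is at most the number of resets in the phase.

Next, count the pairs of an edge and a phase in which it flips. Charge the first such phase of each edge to its insertion. In any later such phase, the edge is one of at most $\alpha n$ edges present at the first reset. There are at most $N/(bm)$ phases after the first. Therefore
\[ F\le2\alpha N+\gamma\alpha N+K\Bigl(|U|+\frac{\alpha nN}{bm}\Bigr)\le(\gamma+3)\alpha N+K|U|\le\frac{\Delta N}2+K|U|. \]
Every reset flips more than $\Delta$ edges, so $\Delta N\le F$. Hence $F\le2K|U|$. This holds for every finite initial part of the execution. So \BF\ terminates after each update and performs at most $2K|U|$ flips in total.
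\end{proof}

\section{The lower bound}\label{sec:lower}

Fix an integer $D\ge8$.

\begin{defi}[Schedule]
An \emph{$i$-schedule} consists of a $D$-regular simple graph, a timeline $[L]$, and a set $A(v)\subseteq[L]$ of $2^i$ \emph{visits} for each node $v$. An edge $uv$ is \emph{alive} during the smallest interval containing $A(u)\cup A(v)$. Let $F_t$ be the graph of edges alive at time $t$. We require the following.
\begin{enumerate}
\item For each $t$, the graph $F_t$ has an acyclic $1$-orientation in which every node visited at time $t$ has out-degree $0$.
\item For each edge $uv$, there are $2^i+1$ increasing times that are alternately visits of $u$ and of $v$.
\end{enumerate}
\end{defi}

By item 1, each $F_t$ is a forest, and adjacent nodes have no visit in common.

\begin{lem}\label{lem:schedule}
For every $i\ge0$ there is an $i$-schedule on $n_i$ nodes, where $\log^*n_i\le i+\log^*D+O(1)$.
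\end{lem}
\begin{proof}
\textbf{The base case.} Take the $D$-dimensional hypercube on $\{0,\dots,2^D-1\}$, and visit node $v$ at time $v+1$. Item 2 is immediate. Suppose that an edge whose endpoints differ in bit $j$ is alive at time $t+1$. Then both endpoints agree with $t$ in all higher bits. Direct the edge toward the endpoint that agrees with $t$ in bit $j$. An out-edge of $v$ must then change the highest bit in which $v$ differs from $t$. This gives item 1.

\medskip\noindent\textbf{The doubling step.} Take an $i$-schedule with timeline $[L]$, and write $a(v)=\min A(v)$. Consider the complete $D$-ary tree with leaf set $\Z_D^L$, in which the ancestor of a leaf $x$ at height $\ell$ is $x^{(\ell)}=(x_{\ell+1},\dots,x_L)$. The new timeline is a depth-first tour of this tree. It has one time step for entering each tree node and one for leaving it.

The new nodes are the pairs $(v,x)$ of an old node and a leaf. We visit $(v,x)$ on entering and on leaving $x^{(\ell)}$, for each $\ell\in A(v)$. This gives $2^{i+1}$ visits.

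At each old node $v$, label the incident edges $e$ by distinct values $\pi_v(e)\in\Z_D$. For each old edge $e=uv$ with $a(u)<a(v)$ and each leaf $x$, create a new edge
\[ (e,x)\quad\text{joining}\quad(u,x)\quad\text{and}\quad(v,x'), \]
where $x'$ is obtained from $x$ by adding $\pi_v(e)$ to coordinate $a(v)$. The copies of $e$ form a perfect matching between the copies of $u$ and the copies of $v$. So the new graph is simple and $D$-regular.

The leaves $x$ and $x'$ have the same ancestors at all heights $\ell\ge a(v)$. Hence both endpoints of $(e,x)$ are visited only at ancestors of $x$. The tour enters these ancestors in decreasing order of height and leaves them in increasing order. So $2^i+1$ alternating visits become $2(2^i+1)-1=2^{i+1}+1$ alternating visits. This proves item 2.

For item 1, fix a time at which the tour enters or leaves a tree node $y$. For a leaf $x$, let $\ell(x)$ be the height of the lowest common ancestor of $x$ and $y$. For a new node $(w,x)$, put
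\[ h(w,x)=\max\{\ell(x),a(w)\}. \]
The edge $(e,x)$ is alive exactly when $\ell(x)\le\max(A(u)\cup A(v))$. We orient the alive edges as follows.
\begin{itemize}
\item If $\ell(x)\ge a(v)$, call $(e,x)$ \emph{ordinary}. The old edge $e$ is alive at the old time $\ell(x)$, and we copy its direction from $F_{\ell(x)}$. We have $h(u,x)=\ell(x)$. Also $h(v,x')=\ell(x)$: if $\ell(x)>a(v)$ then $\ell(x')=\ell(x)$, and if $\ell(x)=a(v)$ then $\ell(x')\le a(v)$.
\item If $\ell(x)<a(v)$, call $(e,x)$ \emph{special}, and direct it from $(v,x')$ to $(u,x)$. Here $h(v,x')=a(v)>h(u,x)$. The tree node $y$ has height below $a(v)$, and $y_{a(v)}=x_{a(v)}$. So $\pi_v(e)=x'_{a(v)}-y_{a(v)}$, and each node has at most one special out-edge.
\end{itemize}

The ordinary out-edges of $(w,x)$ are copies of distinct out-edges of $w$ in $F_{h(w,x)}$. So there is at most one, and there is none if $h(w,x)\in A(w)$. A node with a special out-edge has $h(w,x)=a(w)\in A(w)$. Hence all out-degrees are at most $1$.

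If $(w,x)$ is being visited, then $y=x^{(\ell)}$ for some $\ell\in A(w)$. Then $h(w,x)=\ell$, so the node has no ordinary out-edge. It has no special out-edge either, because $y$ has height at least $a(w)$.

Finally, $h$ is constant along ordinary edges and decreases along special ones. A directed cycle would therefore consist of ordinary edges with a common value of $h$. It would project to a closed directed walk in $F_h$, which is impossible. This proves item 1.

\medskip\noindent\textbf{Size.} Let $S_i$ be the maximum of the number of nodes and the length of the timeline. Then $S_0=2^D$ and $S_i\le S_{i+1}\le4S_iD^{S_i}$. Since $S_i\ge2^D\ge256$, this gives $S_{i+1}^2\le2^{S_i^2}$. Hence $\log^*n_i\le i+\log^*(4^D)\le i+\log^*D+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $D=8\lceil\Delta/\alpha\rceil$. If $c_1$ is large enough, Lemma~\ref{lem:schedule} provides an $i$-schedule with $i=d-O(1)\ge0$ and $n_i\le\nu$.

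For general graphs, replace each edge by $\alpha$ parallel copies. For simple graphs, replace each node by $\alpha$ copies with the same visits, and each edge by a complete bipartite graph between the copies. In both cases we get an $\alpha D$-regular graph on $n'\le n$ nodes, which we pad with isolated nodes. Each $F_t$ now has an acyclic $\alpha$-orientation. Giving the out-edges of each node distinct colors from $[\alpha]$ splits it into $\alpha$ forests.

The update sequence passes through $F_1,\dots,F_L$, starting and ending with the empty graph. At each step it performs the deletions before the insertions, so it is arboricity $\alpha$-preserving. Each edge is inserted once and deleted once, so $|U|=\alpha Dn'$.

Take any sequence of $\Delta$-orientations, and look at the orientations it gives to the graphs $F_t$. Call a visit of $v$ \emph{bad} for an incident edge if that edge points out of $v$ at that time. Each visit is bad for at most $\Delta$ edges, so there are at most $\Delta2^in'$ bad pairs of a visit and an edge.

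Each edge has $2^i+1$ alternating visits. It must flip between two consecutive ones unless one of them is bad for it. Each bad pair excuses at most two such flips. The number of flips is therefore at least
\[ 2^i\cdot\frac{\alpha Dn'}2-2\Delta2^in'\ \ge\ \frac{2^i\alpha Dn'}4=2^{i-2}|U|=\Omega(2^d|U|). \qedhere \]
\end{proof}

\begin{thebibliography}{99}

\bibitem{as87} N.~Alon and B.~Schieber. Optimal preprocessing for answering on-line product queries. Technical Report 71/87, Tel Aviv University, 1987.

\bibitem{bb20} E.~Berglin and G.~S. Brodal. A simple greedy algorithm for dynamic graph orientation. \emph{Algorithmica}, 82, 2020.

\bibitem{bf99} G.~S. Brodal and R.~Fagerberg. Dynamic representations of sparse graphs. In \emph{WADS}, 1999.

\bibitem{cv86} R.~Cole and U.~Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. \emph{Information and Control}, 70, 1986.

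\bibitem{ct06} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Wiley, second edition, 2006.

\bibitem{dhu26} L.~Dhulipala. Dynamic graph orientation in $O(\log\log n)$ amortized time. arXiv:2612.09982, 2026.

\bibitem{hs86} S.~Hart and M.~Sharir. Nonlinearity of Davenport--Schinzel sequences and of generalized path compression schemes. \emph{Combinatorica}, 6, 1986.

\bibitem{htz14} M.~He, G.~Tang, and N.~Zeh. Orienting dynamic graphs, with applications to maximal matchings and adjacency queries. In \emph{ISAAC}, 2014.

\bibitem{hw26} S.~Hiken and N.~Wein. Dynamic edge orientation on low-arboricity graphs: Breaking the $\log n$ barrier. arXiv:2611.10161, 2026.

\bibitem{ks18} H.~Kaplan and S.~Solomon. Dynamic representations of sparse distributed networks: A locality-sensitive approach. In \emph{SPAA}, 2018. arXiv:1802.09515.

\bibitem{kk19} D.~Kempa and T.~Kociumaka. String synchronizing sets: Sublinear-time BWT construction and optimal LCE data structure. In \emph{STOC}, 2019.

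\bibitem{kkps14} T.~Kopelowitz, R.~Krauthgamer, E.~Porat, and S.~Solomon. Orienting fully dynamic graphs with worst-case time bounds. In \emph{ICALP}, 2014.

\bibitem{kow07} \L.~Kowalik. Adjacency queries in dynamic sparse graphs. \emph{Information Processing Letters}, 102, 2007.

\bibitem{dens26} G.~Marques Domingues, D.~Erman, M.~H. Nguyen, and S.~Solomon. Dynamic edge orientation in iterated logarithmic time. arXiv:2612.13679, 2026.

\bibitem{msu97} K.~Mehlhorn, R.~Sundar, and C.~Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. \emph{Algorithmica}, 17, 1997.

\bibitem{ns13} O.~Neiman and S.~Solomon. Simple deterministic algorithms for fully dynamic maximal matching. In \emph{STOC}, 2013.

\bibitem{st83} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{Journal of Computer and System Sciences}, 26, 1983.

\end{thebibliography}

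\appendix
\section{Entropy inequalities}\label{app}

For $p,p'\ge0$, the function $g(p,p')=(p+p')\log(p+p')-p\log p-p'\log p'$ equals $p+p'$ times the binary entropy of $p/(p+p')$. Hence $g(cp,cp')=c\,g(p,p')$ and $g(p,p')\le p+p'$. Its partial derivative in $p$ is $\log((p+p')/p)\ge0$, so $g$ is nondecreasing in each argument. In particular, $g(p,p')\ge2\min\{p,p'\}$. For $k=k_0+\dots+k_h$, the definition of $g$ telescopes to
\begin{equation}\label{eq:telescope}
k\log k=\sum_{j=0}^hk_j\log k_j+\sum_{j=1}^hg(k_j,\,k_0+\dots+k_{j-1}).
\end{equation}

The log sum inequality~\cite{ct06} states that for $a_j\ge0$ and $\Lambda_j>0$,
\[ \sum_ja_j\log\frac{a_j}{\Lambda_j}\ge\Bigl(\sum_ja_j\Bigr)\log\frac{\sum_ja_j}{\sum_j\Lambda_j}. \]

\end{document}
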